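\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\wC}{\widetilde C}
\DeclareMathOperator{\self}{sl}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{quest}[teo]{Question}
\newtheorem{defin}[teo]{Definition}

\begin{document}
\title{Quasi-positive links bound holomorphic curves in Stein domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57K33, 57K43, 32Q28, 32H35}

\begin{abstract}
We prove three existence results for embedded holomorphic curves in complex dimension two. First, the set of transverse links that bound a holomorphic curve in a Stein domain is invariant under Stein homotopy. Secondly, every quasi-positive braid in a positive allowable open book bounds a holomorphic curve, for every Stein structure in the homotopy class determined by the open book's factorisation. Together with a theorem of Hayden, this extends the characterisation of Rudolph and Boileau--Orevkov from the three-sphere to all Stein fillable three-manifolds. Finally, through every point of every Stein surface there is a properly embedded holomorphic disk, and a properly embedded holomorphic curve of any given topological type.
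\end{abstract}
\maketitle

\section{Introduction}
A smooth complex curve in $\C^2$ that is transverse to the unit sphere meets it in a link. Rudolph \cite{Rudolph} proved that every quasi-positive link arises in this way, and Boileau and Orevkov \cite{BO} proved that no other link does. Hence, in the round ball, an existence problem in complex analysis is answered in terms of braids.

In other Stein domains the known results are mostly necessary conditions. Hayden \cite{Hayden} showed that the boundary of a holomorphic curve is a quasi-positive braid in a positive open book. He presented this as the first half of a characterisation, leaving the converse open. Building on his work, Alfieri and Cavallo \cite{AC} proved that such a link $T$ in a rational homology sphere satisfies
\begin{equation}\label{eq:tau}
 2\tau_\xi(T)-|T|=\self_\Q(T)\:,
\end{equation}
and derived obstructions from Heegaard Floer homology. In this paper we construct the curves.

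\subsection*{Fillable links}
A \emph{Stein domain} is a compact regular sublevel set $W=\{\rho\leq0\}$ of a strictly plurisubharmonic function on a complex surface. A \emph{curve in $W$} is a set $C=\wC\cap W$, where $\wC$ is a smooth closed complex curve in a neighbourhood of $W$, transverse to $\partial W$. Its boundary is positively transverse to the contact structure of complex tangencies. We say that a transverse link is \emph{fillable in $W$} if it is transversely isotopic to the boundary of a curve in $W$.

\begin{quest}\label{quest}
 Which links are fillable in a given Stein domain? Does the answer depend on more than the symplectic topology of the domain?
\end{quest}

The second part is not a formality. When a domain grows, the analytic continuation of a curve may fail to exist, and when it exists it usually acquires new topology. The standard way to push the boundary of a curve outwards \cite{FG,Globevnik,DF} creates self-intersections, and in complex dimension two these cannot be removed by general position.

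\subsection*{Main results}
A \emph{Stein homotopy} is a smooth family of Stein domain structures on one compact manifold; the complex structure is allowed to vary. Along any smooth family of Stein domains we use Gray's theorem to identify the contact boundaries, and hence their transverse isotopy classes of links.

\begin{teo}\label{teo:main}
 If two Stein domains are joined by a Stein homotopy then the same transverse links are fillable in them.
\end{teo}

Stein structures that are homotopic as Weinstein structures are Stein homotopic \cite{CE}. Therefore, fillability depends only on the Weinstein homotopy class of $W$.

To state the characterisation we recall the language of \cite{Hayden}. Let $S$ be a compact connected oriented surface with boundary, and $P$ a finite set of interior points. A diffeomorphism of $(S,P)$ fixing $\partial S$ determines an open book, its contact structure, and a transverse closed braid. A transverse link is \emph{Stein quasi-positive} if it is obtained from a diffeomorphism $\sigma\circ\phi$, where $\sigma$ is a product of positive half-twists along arcs joining points of $P$, and $\phi$ is a product of positive Dehn twists along curves in $S\setminus P$ that are homologically non-trivial in $S$. The factorisation of $\phi$ defines a Lefschetz fibration, whose total space $W_\phi$ has a Stein structure that is well defined up to homotopy \cite{LP,AO}.

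\begin{teo}\label{teo:qp}
 A transverse link in a contact three-manifold is fillable in some Stein filling if and only if it is Stein quasi-positive. Furthermore, the link defined by $\sigma\circ\phi$ is fillable in every Stein domain that is Stein homotopic to $W_\phi$.
\end{teo}

The ``only if'' part is Hayden's theorem. As a consequence of the other part, Equation \eqref{eq:tau} holds for all Stein quasi-positive links in rational homology spheres.

Our results are based on the following extension theorem. The precise meaning of approximation is given in Definition \ref{def:approx}.

\begin{teo}\label{teo:extension}
 Let $W_t$, $t\in[0,1]$, be a smooth increasing family of Stein domains in a complex surface, and let $C$ be a curve in $W_0$. Then there is a curve $C'$ in $W_1$, diffeomorphic to $C$, whose boundary is transversely isotopic to $\partial C$. One can choose $C'$ to approximate $C$ on any compact subset of the interior of $W_0$.
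\end{teo}

\subsection*{Further applications}
Forstneri\v c and Globevnik \cite{FG,Globevnik} proved that a proper holomorphic disk passes through every point of a Stein manifold of dimension at least two, and Drinovec Drnov\v sek and Forstneri\v c \cite{DF} treated other bordered surfaces. These curves can be chosen embedded in dimension at least three, while in dimension two they are immersed. Embeddings of all topological types were constructed in $\C^2$ by Alarc\'on and L\'opez \cite{AL}. As far as we know, the problem was open for a general Stein surface even in the case of the disk.

\begin{teo}\label{teo:proper}
 Let $X$ be a Stein surface and $p\in X$. Then there is a proper holomorphic embedding of the open unit disk in $X$ whose image contains $p$. Moreover, every connected open orientable surface is diffeomorphic to a properly embedded complex curve in $X$ through $p$.
\end{teo}

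Finally, Alfieri and Cavallo consider links $N_k$ in $L(9,2)$ and a rational homology ball Stein filling $(W,J)$ in which $N_3$ bounds a connected curve. They conjecture that $N_{3d}$ bounds no curve in $(W,J)$ for $d\geq2$. We show by a short independent argument that the opposite holds.

\begin{prop}\label{prop:last}
 The link $N_{3d}$ bounds a curve in $(W,J)$ for every $d\geq1$.
\end{prop}

Several of our tools are classical. We enlarge domains by Grauert's method of convex bumps. Shears and convex polytopes have been used to embed curves in $\C^2$ and in its convex domains \cite{FW,AL,AL2}. The curves in the proof of Theorem \ref{teo:qp} are built over a thin neighbourhood of a tree, following Rudolph and Orevkov \cite{Rudolph,Orevkov}, and Lemma \ref{lemma:Morse} is a version of the Morse theory in \cite{Hayden}. The new ingredient is Proposition \ref{prop:clear}, which moves an arbitrarily complicated curve off a flat face without changing its transverse boundary.

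We do not decide whether sharpness of the slice-Bennequin inequality implies fillability. This is open already in the four-ball \cite{BZ}, although its three-dimensional analogue was recently proved \cite{IS}. Nor do we treat surfaces that are merely symplectic.

\section{Curves in polyhedra}\label{section:two}
In a holomorphic chart we write $z=x+iy$ and $w=u+iv$, and we set $d^c\rho=-d\rho\circ J$. Stein domains are allowed to be disconnected; each component has connected boundary.

\subsection{Polyhedra}
Let $W=\{\rho\leq0\}$ be a Stein domain. For $i=1,\dots,m$ let $\ell_i$ be a pluriharmonic function on an open set $U_i$, such that $W\cap U_i\cap\{\ell_i\geq-3\eta\}$ is compact for some $\eta>0$. We put $\ell_i=-\infty$ outside $U_i$, and
\[D=W\cap\{\ell_1\leq0\}\cap\dots\cap\{\ell_m\leq0\}\:.\]
The functions $\rho,\ell_1,\dots,\ell_m$ are the \emph{constraints} of $D$. A constraint is \emph{active} at a point if it vanishes there, and a \emph{conormal} at a point of $\partial D$ is a convex combination of the differentials of the active constraints. The \emph{face} of $\ell_i$ is $D\cap\{\ell_i=0\}$.

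\begin{defin}
 The set $D$ is a polyhedron if no conormal is zero. A curve in $D$ is a set $C=\wC\cap D$, where $\wC$ is a smooth closed complex curve in a neighbourhood of $D$, such that no conormal at a point of $C$ vanishes on $T\wC$.
\end{defin}

We call the last requirement \emph{transversality}. It is an open condition. It holds at a point if the active constraints have independent differentials on $\wC$, or if they all have positive derivative along one vector tangent to $\wC$.

Fix a smooth convex function $\theta$ that vanishes exactly on $(-\infty,-1]$ and satisfies $\theta(0)=1$.

\begin{lemma}\label{lemma:round}
 For small $\epsilon>0$ the set $D^\epsilon=\{e^{\rho/\epsilon}+\sum_i\theta(\ell_i/\epsilon)\leq1\}\subset D$ is a Stein domain, and $C\cap D^\epsilon$ is a curve in it. The bound on $\epsilon$ is uniform in compact families of pairs $(D,C)$.
\end{lemma}
\begin{proof}
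 The defining function is strictly plurisubharmonic. On $\partial D^\epsilon$ some summand is at least $1/(m+1)$. If points of $\partial D^\epsilon$ converge to $q$ as $\epsilon\to0$, then the summands of the constraints that are not active at $q$ tend to zero together with their differentials. Hence, the differential of the defining function, suitably normalised, accumulates only at conormals. The claims follow by compactness.
\end{proof}

Thus a curve in a polyhedron has a transverse boundary, whose isotopy class is constant in families. Our families will be obtained by varying the constraints in contractible sets of parameters, so the resulting identifications of contact boundaries do not depend on choices. Rounding slightly larger polyhedra also shows that $D$ has a basis of Stein neighbourhoods.

\subsection{Gluing}
Let $C$ be a curve in $D$ and let $\ell$ be one of the $\ell_i$. Near the closure of a Stein neighbourhood $\Omega$ of $D$, the curve $\wC$ is cut out transversely by a holomorphic section $f$ of a line bundle. Suppose that this bundle is trivialised where $\ell\geq-3\eta$. Let $\chi$ be a smooth function of $\ell$, equal to $0$ for $\ell\leq-2\eta$ and to $1$ for $\ell\geq-\eta$. We call $\Omega\cap\{-3\eta<\ell<-\eta/2\}$ the \emph{strip}. Fix finitely many points of $D$ outside the strip.

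\begin{lemma}\label{lemma:glue}
 For every bounded holomorphic function $f'$ on the strip there is a smooth section $b$ over $\Omega$, depending linearly on $f'-f$, such that
 \[F=f+\chi\cdot(f'-f)+b\]
 is holomorphic where $\ell<-\eta/2$, and wherever $f'$ extends holomorphically. The section $b$ and its differential vanish at the chosen points. On a fixed neighbourhood of $D$ its $C^2$-norm is at most a constant times the supremum of $|f'-f|$ on the strip.
\end{lemma}
\begin{proof}
 Take the solution of $\overline\partial b=-(f'-f)\,\overline\partial\chi$ with least $L^2$-norm. The bound follows from H\"ormander's estimate \cite{Hormander} and interior regularity. Near the chosen points $b$ is holomorphic, so we can remove its $1$-jets there by subtracting a linear combination of fixed holomorphic sections.
\end{proof}

\subsection{Approximation}
We always take $\wC$ to be $C$ with an open collar attached.

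\begin{defin}\label{def:approx}
 A construction that produces a curve $C'$ from a curve $C$ in $D$ is approximating if, given $\wC$, a compact set $K$ in the interior of $D$, a point $p\in C\cap K$ and $\epsilon>0$, it can be performed so that:
 \begin{enumerate}
  \item $p\in C'$, and near $K$ the curve $C'$ is a normal graph over $C$ of $C^1$-norm less than $\epsilon$;
  \item there is a smooth $(1+\epsilon)$-quasiconformal embedding $C'\to\wC$, which is a homotopy equivalence and moves the points near $K$ by less than $\epsilon$.
 \end{enumerate}
\end{defin}

A finite composition of approximating constructions is approximating. The quasiconformal bound will be used only to find the conformal type of the disk in Theorem \ref{teo:proper}.

\section{The extension theorem}\label{section:three}
\subsection{Clearing a face}
We call a polyhedron \emph{convex} if all the $U_i$ are equal to one coordinate ball $U\subset\C^2$, the functions $\ell_i$ are real affine, and the real Hessian of $\rho$ is positive definite on $\overline U$. In this case $\Omega$ can be chosen to be convex near each face, so the trivialisation in Lemma \ref{lemma:glue} exists.

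\begin{prop}\label{prop:clear}
 Let $C$ be a curve in a convex polyhedron $D$, and let $\ell$ be an affine constraint. After an arbitrarily small perturbation of the affine constraints, $C$ can be deformed through curves in $D$ to a curve that is disjoint from the face of $\ell$. The construction is approximating.
\end{prop}

If $\ell=u$ then the shear $(z,w)\mapsto(z+te^{Nw},w)$ is very close to the identity on compact subsets of $\{u<0\}$, and for large $t$ it moves the whole face out of $D$. Being injective, it creates no double points. The difficulty is to preserve transversality where the curve meets the edge of the face.

\begin{proof}
 \emph{Step 1: general position.} We call the constraints other than $\ell$ \emph{sides}. A \emph{corner} is a point of $C$ on the face at which a side is active. By Sard's theorem we can change the constant terms of the affine constraints so that there are finitely many corners $p_j$, exactly one side $\varphi_j$ is active at $p_j$, and $d\ell$ and $d\varphi_j$ are independent on $T_{p_j}\wC$. These conditions are stable under small changes of the hyperplane $\{\ell=0\}$.

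 Choose complex affine coordinates with $\ell=u$, and write $w_j=iv_j=w(p_j)$. We may assume that $\partial_z\varphi_j(p_j)\neq0$, by tilting the hyperplane about $p_j$. We may also assume that $w_i\neq w_j$ for $i\neq j$, by tilting it about the real line through $p_i$ and $p_j$.

 Transversality gives $dw\neq0$ on $\wC$ along the face. So, for $\eta$ small, $\wC$ is locally a graph $z=\zeta(w)$ where $u\geq-3\eta$. We use $u$ and $v$ as local coordinates on such graphs. We have $\partial_v(\varphi_j|_{\wC})\neq0$ at $p_j$. We also take $\eta$ so small that $u<-3\eta$ on the set $K$ of Definition \ref{def:approx}.

 \emph{Step 2: right angles.} We deform $C$ so that
 \begin{equation}\label{eq:right}
  \partial_u(\varphi_j|_{\wC})=0\quad\text{at every corner }p_j\:.
 \end{equation}
 Define $c_j$ by $2\partial_z\varphi_j(p_j)\,c_j=-\partial_u(\varphi_j|_{\wC})(p_j)$; the right-hand side is real. For small $\nu,\delta>0$ put
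 \[\omega_j(w)=\Big(1-\frac{w-w_j}{\delta}\Big)^{-\nu}\:.\]
 This is holomorphic for $u<\delta$, and for $u\leq0$ we have $|\omega_j|\leq1$ and $|\arg\omega_j|\leq\nu\pi/2$. For fixed $\nu$ and $\delta\to0$ it tends to zero away from $w_j$. Let
 \[h_0(w)=\sum_jc_j\int_{w_j}^w\omega_j(s)\,ds+r(w)\:,\]
 where the interpolation polynomial $r$ is chosen so that $h_0(w_j)=0$ and $h_0'(w_j)=c_j$. As $\delta\to0$ both $r$ and $h_0$ tend to zero, while $h_0'$ stays bounded and tends to zero away from the $w_j$.

 Apply Lemma \ref{lemma:glue} to $f'=f(z-th_0(w),w)$ for $t\in[0,1]$, with the corners and $p$ as the chosen points. Away from the face the resulting curves are $C^1$-close to $C$. Near the face they are graphs $z=\zeta+th_0+e_t$, where $e_t\to0$ in $C^1$. Hence, transversality needs checking only near the corners. Near $p_j$ the derivative $\partial_v$ of $\varphi_j$ along the curve changes by
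 \[2t\re\big(i\,\partial_z\varphi_j\cdot c_j\omega_j\big)+o(1)\:.\]
 Since $\partial_z\varphi_j(p_j)c_j$ is real and $\omega_j$ is almost real, this is as small as we wish if $\nu$, the neighbourhood of $p_j$, and then $\delta$ are small. So the derivative does not vanish, transversality holds, and the corners remain the points $p_j$. At $t=1$ we get Equation \eqref{eq:right}. We rename this curve $C$, and choose $\Omega$ and $f$ again.

 \emph{Step 3: the shear.} For large $N$ put $h(w)=\exp(Nw+q(w))$, where $q$ is a polynomial such that
 \[q'(w_j)=0\quad\text{and}\quad\partial_z\varphi_j(p_j)\cdot h(w_j)>0\quad\text{for all }j\:.\]
 We can take $q(w_j)\in i[0,2\pi]$, so $q$ can be chosen with degree and coefficients bounded independently of $N$. Fix $R$, also independent of $N$, with $R|h|>2\operatorname{diam}U$ on $U\cap\{u=0\}$. Below $c$ denotes positive constants that do not depend on $N$.

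 Apply Lemma \ref{lemma:glue} to $f(z-th(w),w)$ for $t\in[0,R]$, and call the result $F_t$. The correction $b$ is exponentially small in $N$. Let $a=(\zeta(w),w)$ be a point of $\wC$ close to $C$ with $-\eta\leq u\leq0$. As long as $a+(th(w),0)$ lies in a fixed small neighbourhood of $D$, the implicit function theorem gives a zero
 \[\Psi_t(a)=\big(\zeta(w)+th(w)+e_t(w),\,w\big)\]
 of $F_t$. The map $\Psi_t$ is holomorphic and injective, and $e_t,e_t'$ are exponentially small. We omit exponentially small terms from now on, since all our inequalities will have a margin that is a power of $N$.

 Put $\lambda=(\log N)/N$. For $u\leq-2\lambda$ we have $th=O(N^{-2})$ and $th'=O(N^{-1})$. In this region $\{F_t=0\}$ is $C^1$-close to $C$, and so it is transverse.

 The set $C\cap\{u=0\}$ is a union of arcs, parametrised by $v$, that end at the corners. Lengthen each arc by $N^{-3/2}$ at both ends, and let $\mathcal R\subset\wC$ be the union of the rectangles $-3\lambda\leq u\leq0$ over the longer arcs. By Equation \eqref{eq:right}, on $\wC$ near $p_j$ we have
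 \begin{equation}\label{eq:taylor}
  \varphi_j=\beta_j(v-v_j)+O(|w-w_j|^2)\quad\text{and}\quad\partial_u\varphi_j=O(|w-w_j|)\:,\quad\text{with }\beta_j\neq0\:.
 \end{equation}
 Let $\mathcal R_j$ be the part of $\mathcal R$ near $p_j$ where $|v-v_j|\leq N^{-3/2}$. On $\mathcal R_j$ we have $\arg h=\arg h(w_j)+o(1)$, so the convexity of $\varphi_j$ gives
 \begin{equation}\label{eq:out}
  \varphi_j(\Psi_t(a))\geq\varphi_j(a)+c\,|th(w)|\quad\text{for }a\in\mathcal R_j\:.
 \end{equation}
 Since $\lambda^2=o(N^{-3/2})$, on the edges of $\mathcal R$ where $v$ is constant we have $\varphi_j\geq cN^{-3/2}$. Hence, these edges are never mapped into $D$. For the same reason every zero of $F_t$ in $D$ with $-3\lambda\leq u\leq-2\lambda$ comes from $\mathcal R$. It follows that
 \[C_t=\big(D\cap\{F_t=0\}\cap\{u\leq-2\lambda\}\big)\cup\big(D\cap\Psi_t(\mathcal R)\big)\]
 is compact, and is open in the zero set of $F_t$ in $D$. Thus the $C_t$ form a smooth family of intersections of $D$ with closed complex curves defined near $D$. We have $C_0=C$, and $C_R$ misses the face by the choice of $R$.

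 \emph{Step 4: transversality.} Let $a\in\mathcal R$, suppose that $a'=\Psi_t(a)\in D$, and write $H=th(w)$.

 Assume first that $a\in\mathcal R_j$. Equations \eqref{eq:taylor} and \eqref{eq:out} give $H=O(N^{-3/2})$, and then $th'=O(N^{-1/2})$. So $a'$ is close to $p_j$ and $\partial_v(\varphi_j\circ\Psi_t)$ is close to $\beta_j$. Only $u$ and $\varphi_j$ can be active at $a'$, and their differentials on $C_t$ are independent.

 Now assume that $a$ lies in no $\mathcal R_j$. We claim that $\partial_u(\varphi\circ\Psi_t)>0$ at $a$ for every side $\varphi$ that is active at $a'$. Since $\partial_uu=1$, this gives transversality. We have
 \begin{equation}\label{eq:derivative}
  \partial_u(\varphi\circ\Psi_t)=N\,d\varphi_{a'}(H,0)+d\varphi_{a'}(\zeta',1)+d\varphi_{a'}(q'H,0)\:.
 \end{equation}
 Put $\mu=-\varphi(a)$. As $\varphi(a')=0$, convexity gives
 \[d\varphi_{a'}(H,0)\geq\mu\ \text{ if $\varphi$ is affine,}\qquad d\varphi_{a'}(H,0)\geq\mu+c|H|^2\ \text{ if }\varphi=\rho\:.\]
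 The last two terms of Equation \eqref{eq:derivative} are bounded, which proves the claim when $\mu\geq N^{-1/2}$.

 If $\mu<N^{-1/2}$ then $a$ is close to a corner $p_j$ and $\varphi=\varphi_j$. Equation \eqref{eq:taylor} gives $\mu\geq c|v-v_j|\geq cN^{-3/2}$, and therefore
 \[|w-w_j|=O(\mu+\lambda)=o(N\mu)\:.\]
 Both $d\varphi_a(\zeta',1)$ and $q'$ are $O(|w-w_j|)$. When $\varphi$ is affine we have $d\varphi_{a'}=d\varphi_a$, so the first term of Equation \eqref{eq:derivative} dominates. When $\varphi=\rho$ there is a further error $O(|H|)$. This is dominated as well, because $N(\mu+c|H|^2)\geq2N\sqrt{c\mu}\,|H|$ and $N\sqrt\mu\to\infty$. The claim is proved.

 Finally, in Steps 2 and 3 the new curve is parametrised by a subsurface of $\wC$. The parametrisation is holomorphic near the face, and elsewhere it is as $C^1$-close to the inclusion as we wish. Hence, the construction is approximating.
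\end{proof}

\subsection{Crossing a bump}
\begin{proof}[Proof of Theorem \ref{teo:extension}]
 By compactness it is enough to pass from $W_s$ to $W_t$ for $s<t$ in a neighbourhood of a given $t_0$, provided that this neighbourhood does not depend on the curve.

 Write $W_{t_0}=\{\rho\leq0\}$. Taking the Levi polynomial of $\rho$ as a coordinate makes $\rho$ strictly convex near any boundary point. So we can cover $\partial W_{t_0}$ by finitely many open sets $V\Subset U$, where $U$ is a coordinate ball on whose closure $\rho$ has positive definite Hessian. For $s<t$ close to $t_0$ we have $W_s=\{\rho\leq g_s\}$ and $W_t=\{\rho\leq g_t\}$, where $g_s\leq g_t$ are $C^2$-small and supported in the union of the sets $V$. We split $g_t-g_s$ by a partition of unity. After renaming $\rho$, this reduces the problem to passing from $W=\{\rho\leq0\}$ to $W'=\{\rho-g\leq0\}$, where $g\geq0$ is $C^2$-small and supported in one $V$.

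 Let $C$ be a curve in $W$. Choose a fine net of points $q_i$ in the part of $\partial W$ near the support of $g$, and let $\ell_i=d\rho_{q_i}(\,\cdot-q_i)$. The sets
 \[D_t=\{\rho-tg\leq0\}\cap\bigcap_i\{\ell_i\leq0\}\:,\qquad t\in[0,1]\:,\]
 are convex polyhedra with $D_0=W$, and they converge uniformly to $W$ as the net becomes finer. At a point of $\partial D_t$ the differential of every active constraint is then close to $d\rho$. For $\ell_i$ this holds because strict convexity forces the point to be close to $q_i$. For $\rho-tg$ it holds because $tg=\rho$ is small there, and $|dg|^2\leq\mathrm{const}\cdot g$ for a non-negative function. Hence, for a fine enough net, $\wC\cap D_t$ is a curve in $D_t$ for all $t$.

 Now apply Proposition \ref{prop:clear} to one face of $D_1$. The new curve misses that face, so it remains a curve when the hyperplane is translated outwards until the constraint disappears. The result is again a convex polyhedron, with one affine constraint less. After finitely many steps we have a curve in $W'$. Each step is approximating and takes place in a family of pairs, so Lemma \ref{lemma:round} shows that the transverse boundary has not changed.
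\end{proof}

Note that the number of faces depends on the curve, but the size of the bump does not.

\section{Attaching bands}\label{section:four}
Theorem \ref{teo:extension} enlarges a domain. When a domain shrinks a curve may lose bands, and in this section we show how to attach them again.

\subsection{Half-twists in a contact manifold}
A \emph{box} in $(M,\xi)$ is a positively embedded cylinder $Q=\Delta\times[-h,h]$, with $\Delta$ a disk, such that for some contact form $\alpha$ we have $d\alpha>0$ on each leaf $\Delta\times\{v\}$ and $\alpha>0$ on its boundary. Let $\chi\geq0$ be the product of a bump function of $v$ and a function on $\Delta$ which is constant except on a thin collar, across which it decreases to zero. Then $\alpha_K=\alpha+K\chi\,dv$ is a contact form for all $K\geq0$, because
\[\alpha_K\wedge d\alpha_K=\alpha\wedge d\alpha+K\,dv\wedge(\chi\,d\alpha+\alpha\wedge d\chi)>0\:.\]
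Suppose that a link meets $Q$ in a braid and is transverse outside a compact subset of the interior of $Q$. It is transverse to $\ker\alpha_K$ for suitable $\chi$ and large $K$, so by Gray's theorem it defines a transverse isotopy class in $(M,\xi)$. This class is constant in families of such data. If the link was already transverse, it is the class of the link itself.

Let $T$ be a transverse link meeting $Q$ in a braid with two strands, and let $\Delta$ be a leaf. We write $T^\Delta$ for the class obtained by inserting one positive half-twist. It does not change when the box is deformed or replaced by a smaller one. In particular, it depends only on $T$ and $\Delta$.

\begin{lemma}\label{lemma:box}
 Suppose that in a chart a Stein domain is given by $u+k(z,v)\leq0$, and that the sets $\{k(\cdot,v)\leq c\}$ for $|v|\leq h$ are disks with regular boundary. Then the part of $M=\{u+k=0\}$ over these disks is a box.
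\end{lemma}
\begin{proof}
 On a leaf the form $\alpha=d^c(u+k)$ restricts to $d^ck+k_v\,dk$, where the differentials are taken in $z$. So $\alpha>0$ on the boundary, and $dk\wedge\alpha=|dk|^2dx\wedge dy$. Where $dk=0$ the leaf is positively tangent to $\xi$, and then $d\alpha>0$. Hence, $d(e^{Ak}\alpha)>0$ on the leaves for large $A$.
\end{proof}

Now let $\gamma:[-3,3]\to M$ be an embedded Legendrian arc that meets $T$ exactly at $\gamma(\pm1)$. Positive coordinates $(x,y,v)$ near $\gamma$ are \emph{adapted} if $\gamma(x)=(x,0,0)$ and some positive contact form equals $dv$ along $\gamma$. On the surface $v=\kappa xy$, for small $\kappa>0$, this form restricts to
\[-\big(a(x)+O(\kappa)+O(y)\big)\,y\,dx+\big(\kappa x+O(y)\big)\,dy\:,\qquad a>0\:.\]
Therefore, the disk
\begin{equation}\label{eq:ellipse}
 \Delta=\{v=\kappa xy,\ x^2+Ly^2\leq4\}
\end{equation}
is a leaf of a thin box when $L\gg1/\kappa$, and we set $T^\gamma=T^\Delta$. A convex combination of adapted coordinate systems is adapted near $\gamma$, so $T^\gamma$ depends only on the contact isotopy class of the pair $(T,\gamma)$.

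A \emph{birth} adds to $T$ the boundary of a very small disk, disjoint from $T$, whose characteristic foliation is radial. The result depends only on the component of $M$ that contains the disk.

\begin{lemma}\label{lemma:Morse}
 Let $0$ be a regular value of a strictly plurisubharmonic function $\rho$ with compact sublevel sets, and let $\wC$ be a smooth closed complex curve. Suppose that $\rho|_{\wC}$ has exactly one critical point with value $0$, and that it is non-degenerate. Then the link just above the level $0$ is obtained from the link $T$ just below either by a birth, or as $T^\gamma$ for some $\gamma$.
\end{lemma}
\begin{proof}
 There are coordinates at the critical point in which
 \[\rho=u+|z|^2+O(|z||w|+|w|^2+|z|^3)\quad\text{and}\quad\wC=\{w=-az^2+O(z^3)\}\:,\]
 with $a\geq0$ and $a\neq1$. We substitute $(sz,s^2w)$ for $(z,w)$ and let $s\to0$. The levels $\rho=ts^2$, $|t|\leq1$, converge smoothly on compact sets to $u+|z|^2=t$, with contact form $dv+2x\,dy-2y\,dx$. The links converge to
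 \[(1-a)x^2+(1+a)y^2=t\:,\qquad v=-2axy\:.\]
 Away from the critical point they move by a transverse isotopy. If $a<1$ then a new component appears, and deforming $a$ to $0$ shows that this is a birth.

 If $a>1$ we use the box $\{|z|\leq r,\ |v|\leq1\}$ with $r$ large. For $t=\pm1$ the links meet it in braids $z=\pm\sqrt{-w/a}$. Here $w$ moves upwards, passing to the left of $0$ for $t=-1$ and to the right for $t=1$. So the upper link is $T^\Delta$, where $\Delta$ is the leaf $v=0$. The real axis of $\Delta$ is Legendrian and meets both strands of $T$; let $\gamma$ be a segment of it. With $v'=v+2xy$ the contact form is $dv'-4y\,dx$, so $(x,y,v')$ are adapted after rescaling $x$. On the surface $v'=\kappa xy$ the form is $\kappa x\,dy-(4-\kappa)y\,dx$. For $0<\kappa\leq2$ it has positive differential and is positive on every ellipse $x^2+Ly^2=\mathrm{const}$. This deforms $\Delta$ to a disk as in Equation \eqref{eq:ellipse}, and so $T^\Delta=T^\gamma$. The boxes, the arc and this deformation persist for small $s$.
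\end{proof}

\subsection{Holomorphic bands}
We write $W_c=\{\rho\leq c\}$.

\begin{prop}\label{prop:band}
 Suppose that $\rho$ has no critical values in $[a,b]$, where $a<b$, and let $C$ be a curve in $W_a$ with boundary $T$. Then, for every arc $\gamma$ as above, $T^\gamma$ is the boundary of a curve $C'$ in $W_b$. As a surface $C'$ is $C$ with an oriented band attached at $\gamma(\pm1)$, and it can be chosen to satisfy condition (1) of Definition \ref{def:approx}.
\end{prop}
\begin{proof}
 We first find holomorphic coordinates along the arc. Choose an outward vector field $n$ along $\gamma$ with $Jn$ tangent to $\partial W_a$. Approximate $(\gamma,n)$ in $C^\infty$ by a real analytic pair, keeping the points $\gamma(\pm1)$ fixed. Complexifying gives a chart in which the new arc is $[-3,3]\times\{0\}$ and the new vector field is $\partial_u$. A $C^\infty$-small perturbation $W$ of $W_a$ has boundary tangent to $\{u=0\}$ along this arc. This changes $(T,\gamma)$ by a small deformation, so it does not change $T^\gamma$.

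 Near $\gamma$ the domain $W$ is given by $u+k(z,v)\leq0$, where $k$ and $dk$ vanish on $\gamma$. The coordinates $(x,y,v)$ on $\partial W$ are adapted. Strict pseudoconvexity gives $k_{yy}>0$, and after replacing $w$ by $w+Aw^2$ for a large $A$ we have $k\geq c(y^2+v^2)$.

 For small $\kappa>0$ put $w'=u'+iv'=w-\kappa z^2/2$, so that $v'=v-\kappa xy$. Then $W$ is given by $u'+k'(z,v')\leq0$, where
 \[k'(z,v')=k(z,v'+\kappa xy)+\frac\kappa2(x^2-y^2)\:.\]
 The cap $W\cap\{u'\geq-4\kappa\}$ is compact in the chart and lies within $O(\sqrt\kappa)$ of $\gamma$. We have $k'(z,0)=\kappa x^2/2+B(x,y)y^2$, where $B$ is bounded below by a positive constant and is $C^1$-bounded, uniformly in $\kappa$. Near $\gamma$ this function has no critical point other than its minimum, so its sublevel sets up to level $4\kappa$ are disks. By Lemma \ref{lemma:box} the set
 \[Q=\partial W\cap\{u'\geq-4\kappa,\ |v'|\leq h\}\]
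 is a box for small $h$. Its central leaf contains the disk of Equation \eqref{eq:ellipse}, so a half-twist in $Q$ produces $T^\gamma$.

 In the cap $C$ consists of two graphs $z=\zeta_\pm(w')=\pm1+O(\kappa+|w'|)$, along which the defining function of $W$ increases with $u'$. Hence, $C$ restricts to a curve in each polyhedron $D_t=W\cap\{u'\leq t\}$, $-3\kappa\leq t\leq\kappa$. By Lemma \ref{lemma:box} the box $Q$ persists in the rounded boundaries. It is therefore enough to insert the half-twist in $D=D_{-3\kappa}$.

 Put $w_0=-3\kappa$ and $Z=(2z-\zeta_+-\zeta_-)/(\zeta_+-\zeta_-)$. In the cap we can take $f=Z^2-1$. The segment $\{w'=w_0,\ Z\in[-1,1]\}$ lies in the interior of $W$. Let $E\subset\C$ be a filled ellipse very close to $[0,1]$, with $0$ in its interior and $1$ on its boundary. Let $G$ be a conformal map of the closed left half-plane onto $E$ with $G(\infty)=1$; it extends across the boundary. Set
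 \[f'=Z^2-G\Big(\frac{w'-w_0}{\delta}\Big)\:.\]
 As $\delta\to0$ we have $f'\to f$ away from $w'=w_0$. Lemma \ref{lemma:glue} gives a section $F$ whose correction term tends to zero in $C^2$. Away from $w'=w_0$ its zero set is $C^1$-close to $C$. Near $w'=w_0$ its zero set stays close to the segment above, so the only constraint that can be active on it is $u'-w_0$. There it is a smooth double cover of the $w'$-plane with one branch point, and this point lies in the interior of $D$. So $C'=D\cap\{F=0\}$ is a curve, obtained from $C$ by attaching a band.

 Along the face $G$ runs once counterclockwise around $\partial E$, so the two strands of $\partial C'$ perform one positive half-twist. Thus $\partial C'=T^\gamma$. We conclude by applying Theorem \ref{teo:extension} to the roundings of the $D_t$, and then to an increasing family from $W$ to $W_b$.
\end{proof}

\section{Applications}\label{section:five}
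\subsection{Proof of the main results}
\begin{prop}\label{prop:levels}
 If $\rho$ has no critical values in $[a,b]$ then the same links are fillable in $W_a$ and $W_b$.
\end{prop}
\begin{proof}
 One direction is Theorem \ref{teo:extension}. Let $C$ be a curve in $W_b$. Choose $a_0<a$, close to $a$, which is a regular value of $\rho|_C$. After a small perturbation between the levels $a_0$ and $b$, the restriction of $\rho$ to this part of $C$ is a Morse function with distinct critical values. By Lemma \ref{lemma:Morse}, $\partial C$ is obtained from $\partial(C\cap W_{a_0})$ by finitely many births and operations $T\mapsto T^\gamma$, say $m$ of them.

 Choose $a_0<a_1<\dots<a_m=a$. We show by induction that the link after $i$ operations is fillable in $W_{a_i}$. A birth is realised by a complex tangent line to the boundary in a convex chart, pushed slightly inwards and away from the existing curve; then we apply Theorem \ref{teo:extension}. For the other operation, a transverse isotopy extends to a contact isotopy, which carries $\gamma$ to an arc for the boundary of the curve already constructed. Then we apply Proposition \ref{prop:band}.
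\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:main}]
 By Proposition \ref{prop:levels} we may shrink all the domains slightly, so that the complex structures $J_t$ are defined on a neighbourhood $X$ of a fixed domain $W$. We show that the set of fillable links is locally constant in $t$. By Hamilton's stability theorem \cite{Hamilton}, for $t$ close to $t_0$ there is a holomorphic embedding $(W,J_t)\to(X,J_{t_0})$ that is $C^\infty$-close to the inclusion. Write $W=\{\rho\leq0\}$ in $(X,J_{t_0})$ and fix a small $\epsilon>0$. For $t$ close enough, the image of the embedding is $\{\rho'\leq0\}$, where $\rho'$ is $C^2$-close to $\rho$ and equal to it on $\{\rho\leq-\epsilon\}$. By Proposition \ref{prop:levels} both domains have the same fillable links as $\{\rho\leq-\epsilon\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:qp}]
 In view of \cite{Hayden} and Theorem \ref{teo:main}, it is enough to fill the link defined by $\sigma\circ\phi$ in one Stein domain in the class of $W_\phi$. Realise $S$ as a regular sublevel set $\{\psi\leq0\}$ of a strictly subharmonic function on an open Riemann surface. Let $Y$ be the complex manifold $\Sym^{|P|}(S\setminus\partial S)$.

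 A positive half-twist is represented by a path in $Y$ that avoids the discriminant, followed by the boundary of a small holomorphic disk meeting the discriminant once and transversely, followed by the reverse path. So the factorisation of $\sigma$ gives a map to $Y$ from a planar tree with disks attached at its ends. This map is holomorphic near the disks. By Mergelyan's theorem for maps to complex manifolds \cite{FFW}, it is a uniform limit of maps that are holomorphic on neighbourhoods of this set. Restrict a close approximation to a thin Jordan neighbourhood with analytic boundary, and identify the latter with $\overline\D$. The resulting family of divisors is a smooth complex curve $C\subset\overline\D\times(S\setminus\partial S)$ whose boundary is the closed braid $\sigma$.

 For large $K$ the set $V=\{e^{K(|w|^2-1)}+e^{K\psi}\leq1\}\subset\overline\D\times S$ is a Stein domain, and $C\cap V$ is a curve in it with the same boundary braid. Its contact form is $g\,d(\arg w)+d^ce^{K\psi}$, where $g>0$ for $w\neq0$. This form is adapted to the open book $\arg w$, which has page $S$ and trivial monodromy.

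 Place the curves of the factorisation of $\phi$ on successive pages, in a sector where the braid is trivial. Since they are homologically non-trivial, they are Legendrian for some contact form adapted to the same open book. Any two adapted forms are joined by adding a large multiple of $d(\arg w)$, cut off at the binding, and interpolating linearly \cite{Giroux}. The same addition makes the braid transverse and keeps it so. Gray's theorem and transverse isotopy extension then turn these curves into a Legendrian link $\Lambda\subset\partial V$ in the complement of $C$.

 By Eliashberg's construction \cite{Eliashberg,CE} we can attach Stein $2$-handles along $\Lambda$. Apart from a $C^\infty$-small perturbation of the boundary, this changes $V$ only in an arbitrarily small neighbourhood of $\Lambda$, so $C$ remains a curve. The new domain is $W_\phi$. Legendrian surgery along a curve in a page composes the monodromy with the positive Dehn twist along it \cite{AO}, so the boundary of $C$ is now the link defined by $\sigma\circ\phi$.
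\end{proof}

\subsection{Proper curves in Stein surfaces}
We need to cross critical levels, and we use the following form of Eliashberg's surrounding theorem \cite[Chapter 8]{CE}. Suppose that $a<b$ are regular values of $\rho$ with exactly one critical point between them, which is non-degenerate and has stable disk $E$. Then for every neighbourhood $\Omega$ of $W_a\cup E$ there are a strictly plurisubharmonic function $\rho'$ on $W_b$, constant on the boundary, and a number $c$ such that $W_a\cup E\subset\{\rho'<c\}\Subset\Omega$ and $\rho'$ has no critical values in $[c,\infty)$.

\begin{lemma}\label{lemma:critical}
 In this situation there is an approximating construction that turns a connected curve $C$ in $W_a$ into a curve in $W_b$.
\end{lemma}
\begin{proof}
 The sphere $\partial E$ has dimension at most one. Adding to the defining section of $\wC$ a small generic holomorphic section that vanishes at $p$, we make $C$ disjoint from it. Then a small extension $\wC$ is closed in a neighbourhood $\Omega$ of $W_a\cup E$. Take $\rho'$ and $c$ as above, with $c$ a regular value on $\wC$, and let $C'$ be the component of $\wC\cap\{\rho'\leq c\}$ containing $C$. By the maximum principle no component of $\wC\setminus C'$ is relatively compact in $\wC$, so $C'$ is $C$ with a collar attached. Now apply Theorem \ref{teo:extension} to the sublevel sets of $\rho'$.
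\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:proper}]
 Choose a strictly plurisubharmonic Morse exhaustion of $X$ with distinct critical values and with its global minimum at $p$. Let $W_1\Subset W_2\Subset\cdots$ be regular sublevel sets that exhaust $X$, with at most one critical point between consecutive ones, where $W_1$ is a small convex ball around $p$. A complex line through $p$ gives a disk $C_1\subset W_1$.

 A connected open orientable surface $\Sigma$ is exhausted by compact surfaces $\Sigma_j$, where $\Sigma_1$ is a disk and $\Sigma_{j+1}$ is obtained from $\Sigma_j$ by adding a collar and at most one band. Any two boundary points of a connected curve lie on a Legendrian arc as in Proposition \ref{prop:band}. Using that proposition, Theorem \ref{teo:extension} and Lemma \ref{lemma:critical}, we construct curves $C_j\cong\Sigma_j$ in $W_j$ through $p$.

 At each step we choose a sublevel set $K_j$ with $W_{j-1}\subset K_j\Subset W_j$, so large that $C_j\setminus K_j$ is a collar, and we make $C_{j+1}$ approximate $C_j$ near $K_j$. If the errors decrease fast enough then the curves converge to a smooth closed complex curve $C\subset X$ through $p$. The surface $C\cap K_j$ is a small perturbation of $C_j\cap K_j\cong\Sigma_j$, and the inclusions between these surfaces are, up to isotopy, those of the $\Sigma_j$. Hence, $C$ is diffeomorphic to $\Sigma$.

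 When no bands are added $C$ is simply connected, and we must exclude that it is biholomorphic to $\C$. By condition (2) of Definition \ref{def:approx} we can arrange that each $C\cap K_j$ has a $2$-quasiconformal embedding in the bounded disk $\wC_1$, which is close to the inclusion on a fixed small disk around $p$. So the annuli between this small disk and $\partial(C\cap K_j)$ have bounded moduli. In $\C$ these moduli would tend to infinity. Therefore, $C$ is biholomorphic to the unit disk.
\end{proof}

\section{An example in $L(9,2)$}\label{section:six}
Present $L(9,2)$ as surgery on a Hopf link with framings $-2$ and $-5$. The link $N_k$ of \cite{AC} consists of $k$ parallel meridians of the $(-5)$-framed component. Thus $N_{3d}$ consists of $d$ parallel copies of $N_3$, taken with the framing of the diagram. It is shown in \cite{AC} that $N_3$ bounds a connected curve $C$ in the rational homology ball $(W,J)$.

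\begin{proof}[Proof of Proposition \ref{prop:last}]
 Inverting the linking matrix shows that two of the meridians have rational linking number $2/9$. So $N_3$ has linking number $9\cdot\frac29=2$ with its parallel copy. Since $W$ is a rational homology ball, this is the Euler number of the normal bundle of $C$ relative to that framing.

 The normal bundle of $\wC$ is holomorphically trivial. Choose a holomorphic section $s$ with exactly two simple zeros, both in the interior of $C$. Its winding numbers along the three boundary components, relative to our framing, add up to zero. Since $C$ is connected, and every homotopy class of maps $\wC\to\C^*$ contains a holomorphic map, we can multiply $s$ by a nowhere vanishing function and make all three winding numbers zero.

 A neighbourhood of $C$ is biholomorphic to a neighbourhood of the zero section of its normal bundle \cite{DG}. For small $\epsilon$ the graphs of $\epsilon s,2\epsilon s,\dots,d\epsilon s$ form a reduced complex curve with boundary $N_{3d}$, which is singular only at the two zeros of $s$. It is the zero set of a section of a line bundle on a Stein neighbourhood of $W$. This bundle is generated by its sections, so a small generic perturbation gives a smooth curve with the same boundary link.
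\end{proof}

\begin{thebibliography}{99}
\bibitem{AO} S. Akbulut and B. Ozbagci, \emph{Lefschetz fibrations on compact Stein surfaces}, Geom. Topol. \textbf{5} (2001).
\bibitem{AL} A. Alarc\'on and F. J. L\'opez, \emph{Proper holomorphic embeddings of Riemann surfaces with arbitrary topology into $\C^2$}, J. Geom. Anal. \textbf{23} (2013).
\bibitem{AL2} A. Alarc\'on and F. J. L\'opez, \emph{Complete bounded embedded complex curves in $\C^2$}, J. Eur. Math. Soc. \textbf{18} (2016).
\bibitem{AC} A. Alfieri and A. Cavallo, \emph{Holomorphic curves in Stein domains and the tau-invariant}, arXiv:2310.08657.
\bibitem{BO} M. Boileau and S. Orevkov, \emph{Quasi-positivit\'e d'une courbe analytique dans une boule pseudo-convexe}, C. R. Acad. Sci. Paris \textbf{332} (2001).
\bibitem{BZ} J. Breen and A. Zupan, \emph{Convex ribbon disks, quasipositivity, and Lagrangian sliceness}, arXiv:2611.05331.
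\bibitem{CE} K. Cieliebak and Y. Eliashberg, \emph{From Stein to Weinstein and back}, Amer. Math. Soc. Colloq. Publ. \textbf{59}, 2012.
\bibitem{DG} F. Docquier and H. Grauert, \emph{Levisches Problem und Rungescher Satz f\"ur Teilgebiete Steinscher Mannigfaltigkeiten}, Math. Ann. \textbf{140} (1960).
\bibitem{DF} B. Drinovec Drnov\v sek and F. Forstneri\v c, \emph{Holomorphic curves in complex spaces}, Duke Math. J. \textbf{139} (2007).
\bibitem{Eliashberg} Y. Eliashberg, \emph{Topological characterization of Stein manifolds of dimension $>2$}, Internat. J. Math. \textbf{1} (1990).
\bibitem{FFW} J. E. Forn\ae ss, F. Forstneri\v c and E. F. Wold, \emph{Holomorphic approximation: the legacy of Weierstrass, Runge, Oka--Weil, and Mergelyan}, in Advancements in complex analysis, Springer, 2020.
\bibitem{FG} F. Forstneri\v c and J. Globevnik, \emph{Discs in pseudoconvex domains}, Comment. Math. Helv. \textbf{67} (1992).
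\bibitem{FW} F. Forstneri\v c and E. F. Wold, \emph{Bordered Riemann surfaces in $\C^2$}, J. Math. Pures Appl. \textbf{91} (2009).
\bibitem{Giroux} E. Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proc. ICM Beijing, Vol. II, 2002.
\bibitem{Globevnik} J. Globevnik, \emph{Discs in Stein manifolds}, Indiana Univ. Math. J. \textbf{49} (2000).
\bibitem{Hamilton} R. S. Hamilton, \emph{Deformation of complex structures on manifolds with boundary. I. The stable case}, J. Differential Geom. \textbf{12} (1977).
\bibitem{Hayden} K. Hayden, \emph{Quasipositive links and Stein surfaces}, Geom. Topol. \textbf{25} (2021).
\bibitem{Hormander} L. H\"ormander, \emph{An introduction to complex analysis in several variables}, third edition, North-Holland, 1990.
\bibitem{IS} N. Iida and T. Suzuki, \emph{Bennequin-sharp links are strongly quasipositive}, arXiv:2611.38740.
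\bibitem{LP} A. Loi and R. Piergallini, \emph{Compact Stein surfaces with boundary as branched covers of $B^4$}, Invent. Math. \textbf{143} (2001).
\bibitem{Orevkov} S. Orevkov, \emph{Rudolph diagrams and analytic realization of the Vitushkin covering}, Math. Notes \textbf{60} (1996).
\bibitem{Rudolph} L. Rudolph, \emph{Algebraic functions and closed braids}, Topology \textbf{22} (1983).
\end{thebibliography}

\end{document}
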